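# Finite-time blow-up without symmetry or finite variance for all mass-supercritical focusing Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-mass, negative-energy solution of the focusing mass-supercritical NLS blows up in finite time. This holds in every dimension and for every power, including energy-critical and energy-supercritical powers, with no symmetry or finite-variance assumption. We also complete the scattering/blow-up dichotomy below the ground state in the whole intercritical range, for both the NLS and the inhomogeneous NLS. The proof uses a bounded virial multiplier built from the mass density by a feedback flow across scales.

## 1. Introduction

Consider
$$i\partial_tu+\Delta u+|x|^{-b}|u|^\alpha u=0\quad\text{on }I\times\mathbb R^N,\qquad s_c=\tfrac N2-\tfrac{2-b}{\alpha}.$$
Throughout, $N\ge1$, and either $b=0$, or $0<b<\min\{2,N\}$ and $s_c<1$. Write
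$$\rho=|u|^2,\qquad j=\operatorname{Im}\bar u\nabla u,\qquad \nu=\tfrac1{\alpha+2}|x|^{-b}|u|^{\alpha+2},$$
$$M=\int\rho,\qquad K=\int|\nabla u|^2,\qquad P=\int\nu,\qquad E=\tfrac12K-P.$$

*Solutions* are understood to lie in $C(I;H^1\cap L^{\alpha+2})$, to conserve $M$ and $E$, and to satisfy the local conservation laws (2.1)–(2.2). The usual $H^1$ solutions have these properties when $s_c\le1$ (see [4, 11]). For $b=0$ and larger powers, so do solutions in $C(I;H^m)$ with $m\ge2$, $m>N/2$.

### Previous results

For $b=0$ and $\alpha\ge4/N$, Glassey [13] proved that $E<0$ forces finite-time blow-up if $xu\in L^2$. Ogawa and Tsutsumi [19] removed this assumption for radial data with $N\ge2$, $\alpha\le4$, and for $N=1$, $\alpha=4$. Merle and Raphaël [18] removed it for mass-critical data with mass near that of the ground state. For general data, only "blow-up or unbounded growth" was known for a long time [1, 8, 12, 14, 16].

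Recently Yang [21] proved the conjecture of Holmer and Roudenko [16] that finite-time blow-up always occurs on the unstable side of the ground state for the 3D cubic equation. Liu and Yang [17] extended this to $N\ge2$ and $0<s_c\le\frac12$. They also showed that the estimate on which their method rests fails for $s_c>\frac12$ [17, Remark 3.3].

For $b>0$, Cardoso, Farah, Guzmán and Murphy [3] proved the scattering half of the dichotomy for general data. The blow-up half was known under finite variance [11] or symmetry [6]. For general data it was known when $\alpha\le4/N$, by Bai and Li [2].

### New results

**Theorem 1.** *Let $s_c>0$ and let $u$ be a solution on $I$. Assume either*

* *(a) $E<0$; or*
* *(b) $s_c<1$ and $2K-(N\alpha+2b)P\le-c_0<0$ on $I$.*

*Then $|I|$ is bounded by a finite constant depending only on $N,\alpha,b,M,E$ and, in case (b), on $c_0$.*

The main new cases are all $s_c>\frac12$ when $b=0$, and all $\alpha>4/N$ when $b>0$. They include the 3D quintic NLS and the 3D cubic inhomogeneous NLS. We do not treat positive-energy data at $s_c=1$.

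Let $Q$ be the ground state of $\Delta Q-Q+|x|^{-b}Q^{\alpha+1}=0$, and put $\varsigma=(1-s_c)/s_c$.

**Corollary 2.** *Let $0<s_c<1$. Assume $b=0$, or $N\ge2$ and $0<b<\min\{2,N/2\}$. If $u_0\in H^1$ and $M^\varsigma E<M[Q]^\varsigma E[Q]$, then exactly one of the following holds.*

1. *$M^\varsigma K[u_0]<M[Q]^\varsigma K[Q]$, and $u$ is global and scatters.*
2. *$M^\varsigma K[u_0]>M[Q]^\varsigma K[Q]$, and $u$ blows up in finite time in both time directions.*

*Proof.* The sharp Gagliardo–Nirenberg inequality excludes equality at every time [11], so each inequality persists. Case 1 is [3] for $b>0$ and [1, 9, 10, 14] for $b=0$. In case 2 put $\beta=N\alpha+2b>4$. Since $2K[Q]=\beta P[Q]$,
$$2K-\beta P=\beta E-(\tfrac\beta2-2)K\le\beta\big(E-(M[Q]/M)^\varsigma E[Q]\big)<0.$$
Apply Theorem 1(b). ∎

The mass-critical case follows quickly from an exterior estimate of Zhang [22, Proposition 2.3]. We include a full proof in §5, so that Glassey's theorem is freed of the variance assumption for every $\alpha\ge4/N$.

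**Theorem 3.** *If $b=0$, $\alpha=4/N$ and $E<0$, then $I$ is bounded.*

### The idea

As in [21], we seek a bounded vector field $X$, depending on $\rho(t)$, for which $\int X\cdot j$ obeys a Riccati inequality. Put $\sigma=N-4/\alpha$. The potential energy lives on balls of radius $r$ that carry mass $\gtrsim r^\sigma$. When $\sigma>1$, these balls can form very long filaments of tiny mass, and no uniformly bounded field has $DX=\mathrm{Id}$ along them.

It suffices, however, to have $\operatorname{div}X>N-\sigma$ on these balls, with the symmetric part of $DX$ at most $\mathrm{Id}$ everywhere. In §3 we build a field that finds the $N-\lfloor\sigma\rfloor$ transverse directions. This settles non-integer $\sigma$. For integer $\sigma$ we gain a little in the tangential directions in §4. That construction is in the spirit of Uchiyama [20] and was suggested by the rigidity theorem of De Philippis and Rindler [5].

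## 2. The multiplier and the proof of Theorem 1

A dot denotes $\partial_t$. We write $DX=(\partial_lX_m)_{ml}$, $D^sX$ for its symmetric part, $H[\nabla u]=\operatorname{Re}\sum H_{ml}\partial_mu\,\partial_l\bar u$, and $\rho(B)=\int_B\rho$. Matrices carry the Frobenius norm $|\cdot|$ and inner product "$:$". Set
$$\mathcal Q_\zeta(X)=\int\zeta\big(\dot X\cdot j+2D^sX[\nabla u]\big)+\tfrac12\langle\nabla\Delta\rho,\zeta X\rangle .$$
The local conservation laws are
$$\dot\rho=-2\operatorname{div}j,\tag{2.1}$$
$$\frac d{dt}\int X\cdot j=\mathcal Q_1(X)-\int\Big(\alpha\operatorname{div}X+2b\frac{x\cdot X}{|x|^2}\Big)\nu .\tag{2.2}$$
Here $X\in C^1(I;C_b^3)$, with $X=x$ near $0$ if $b>0$. The time-dependent form of (2.2) follows from the usual one because $j\in C(I;L^1)$.

Given $0<\sigma<N$ and $0<r_1\le1$, put
$$\mathfrak m(r)=r^{1/2}\quad(r\ge r_1),\qquad\mathfrak m(r)=r_1^{1/2}(r/r_1)^\sigma\quad(r\le r_1).$$
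Given $\Lambda$, call $x$ *dense at scale $r$* if $\rho(B(x,r))\ge\Lambda\mathfrak m(r)$.

**Proposition 4.** *Let $0<\sigma<N$. There is $c_*>0$ such that for each small $\delta>0$ there are $\Lambda,\delta'>0$ with the following property. Let $u\in C(I;H^1)$ satisfy (2.1) and $M=1$, and let $0<r_*\le r_1\le1$. Then there is $X\in C^1(I;C_b^3)$ such that, at every time:*

1. *$|X|\le1$ and $|\operatorname{div}X|\le2N$.*
2. *$\operatorname{div}X\ge N-\delta$ at points dense at scale $r_1$, and $\operatorname{div}X\ge N-\sigma+c_*\sqrt\delta$ at points dense at some scale in $[r_*,1]$.*
3. *$\mathcal Q_\zeta(X)\le2\int\zeta|\nabla u|^2+\delta(K+1)$ for every smooth $\zeta(x)$ with $0\le\zeta\le1$ and $\|\nabla\zeta\|_{C^1}\le\delta'$.*

It is essential that no constant depends on $r_*$ or $r_1$.

*Proof of Theorem 1.* We may assume that $I$ is compact. Constants $C$ depend only on $N,\alpha,b,M,E$. We choose $\delta$ small, then $R_0$ large, then $R_1$ large, depending only on the quantities in the theorem.

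**Step 1: the field.** Suppose $\alpha>4/N$ and put $\sigma=N-4/\alpha$. Apply Proposition 4 to $M^{-1/2}R_0^{N/2}u(R_0^2t,R_0x)$ with $r_1=1/R_0$ and $r_*=r_0/R_0$, and scale back. We obtain $X$ with $|X|\le R_0$. For $r\le1$, being dense now means
$$\rho(B(x,r))\ge\eta r^\sigma,\qquad\eta=M\Lambda R_0^{-1/2}.$$
Let $\Omega$ be the set of points dense at some $r\in[r_0,1]$. We claim that
$$\int_{\Omega^c}|u|^{\alpha+2}\le\delta(K+1).\tag{2.3}$$

We argue as in Hedberg [15]. With $\mathcal M$ the maximal operator, for a.e. $x\notin\Omega$ and all $r\in[r_0,1]$,
$$|u(x)|\le Cr\mathcal M(\nabla u)(x)+C\eta^{1/2}r^{-2/\alpha}.$$
Define $r$ by requiring the last term to equal $|u(x)|/2$. There are three cases.

* If $r\in[r_0,1]$, then $|u|^{\alpha+2}\le C\eta^{\alpha/2}\mathcal M(\nabla u)^2$.
* If $r>1$, then $|u|^{\alpha+2}\le C\eta^{\alpha/2}|u|^2$.
* If $r<r_0$, then $|u|\ge\eta^{1/2}r_0^{-2/\alpha}$. Since $u(I)$ is compact in $L^{\alpha+2}$, these points contribute at most $\delta/2$ when $r_0$ is small.

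This proves (2.3) for large $R_0$. Only $r_0$ depends on $u|_I$.

If $\alpha\le4/N$, then $b>0$, and we take $X=0$ and $c_*=1$. In place of (2.3) we use the Gagliardo–Nirenberg bound $\int_{|x|>R_1}\nu\le CR_1^{-b}(K+1)$.

**Step 2: the virial inequality.** Let $\zeta=\zeta_0(x/R_1)$, where $\zeta_0$ is smooth with values in $[0,1]$, vanishes for $|x|\le1$, equals $1$ for $|x|\ge e^{2/\delta}$, and satisfies $|x||\nabla\zeta_0|\le\delta$. Put
$$Z=\int\big((1-\zeta)x+\zeta X\big)\cdot j .$$
For large $R_1$, (2.2) and Proposition 4 give
$$Z'\le2K-\int\big[(1-\zeta)(N\alpha+2b)+\zeta\alpha\operatorname{div}X\big]\nu+C\delta(K+1).\tag{2.4}$$
The bracket is bounded. On $\Omega\cup\{|x|\le R_1\}$ it is at least $4+\epsilon$, where $\epsilon=\alpha c_*\sqrt\delta$. By Step 1,
$$Z'\le(4+\epsilon)E-\tfrac\epsilon2K+C\delta(K+1).$$
In case (a) this gives, for small $\delta$,
$$Z'\le-c(K+1).\tag{2.5}$$
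In case (b) it gives (2.5) whenever $K\ge K_*:=C\delta^{-1/2}$.

Suppose that (b) holds and $K\le K_*$. Let $\mathcal N=\{|x|>R_1\}$ if $b>0$, and $\mathcal N=\{x:\rho(B(x,1))<\eta\}$ if $b=0$. Off $\mathcal N$, the bracket in (2.4) is at least $N\alpha+2b-\alpha\delta$.

We also have $\int_{\mathcal N}\nu\le\delta$. For $b>0$ this follows from Sobolev embedding when $R_1$ is large. For $b=0$, tile space by cubes $\square$ of diameter $1$. A cube meeting $\mathcal N$ has mass at most $\eta$. Since $s_c<1$, interpolation gives $\|u\|_{L^{\alpha+2}(\square)}\le C(K_*)\eta^{c}$ on such a cube. Moreover $\sum_\square\|u\|_{L^{\alpha+2}(\square)}^2\le C(K_*+1)$. So the bound holds for large $R_0$.

Hence $Z'\le-c_0+C\delta(K_*+1)\le-c_0/2$ for small $\delta$. Thus (2.5) holds at all times, with a smaller $c$.

**Step 3: conclusion.** We have $Z^2\le(R_0+e^{2/\delta}R_1)^2MK$. Therefore $Z'\le-c'(1+Z^2)$, and $|I|\le\pi/c'$. ∎

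## 3. The transverse multiplier

**Lemma 5.** *In the setting of Proposition 4, for every $\delta>0$ there are $p>0$, depending only on $N,\sigma,\delta$, and $X_1\in C^1(I;C_b^3)$ such that, for all $\Lambda\ge\Lambda_0(N,\sigma,\delta)$:*

1. *$|X_1|\le\frac12$ and $-\delta\le D^sX_1\le1+\delta$.*
2. *$\operatorname{div}X_1\ge N-\delta$ at points dense at scale $r_1$, and $\operatorname{div}X_1\ge N-\lfloor\sigma\rfloor-\delta$ at points dense at some scale in $[r_*,1]$.*
3. *$\mathcal Q_\zeta(X_1)\le2\int\zeta D^sX_1[\nabla u]+\delta(K+1)$ if $0\le\zeta\le1$ and $\|\nabla\zeta\|_{C^1}\le p$.*

For non-integer $\sigma$, this implies Proposition 4. It suffices to prove the lemma with $C_N\delta$ in place of $\delta$.

From now on $R=e^{-\tau}$, $R'=e^{-\tau'}$ and $0\le\tau\le\tau_*=\log(1/r_*)$. The symbol $\iint$ denotes integration over space and $\tau$. Put $s(\tau)=\frac12$ for $R>r_1$ and $s(\tau)=\sigma$ otherwise, and let
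$$c_1=\tfrac14\min_{s\in\{1/2,\sigma\}}(\lfloor s\rfloor+1-s).$$

### 3.1. An entropy inequality

Let $G(z)=c_A(1+|z|^2/A)^{-A/2}$ be a probability density, with $A\ge4N+10$. For a positive scalar or positive symmetric matrix $L$, let $G_L$ be the mass-preserving dilate of $G$ by $L$. We use three elementary facts.

* If $L\sim R\,\mathrm{Id}$, then $G_L\sim G_R$. Applying any product of derivatives $R\partial_z$, $R\partial_L$ to $G_L$ gives $O(G_R)$.
* (Harnack) $G_R(z+h)\le(1+|h|/R)^AG_R(z)$.
* $G_R*G_{R'}\le CG_{R'}$ for $R\le R'$.

Define
$$\varrho_L=G_L*(1+\rho),\qquad\ell_L=\log\varrho_L,\qquad\mathcal E_L=G_L*\ell_L.$$
Spatial and time derivatives of these functions are always taken at fixed $L$.

**Lemma 6.** *If $A=A(N,c_1)$ is large, then for $L=RL_0$ with $L_0$ fixed, and every symmetric $\mathbb D$ with $0\le\mathbb D\le2$,*
$$-2(\mathrm{Id}-\mathbb D):L\,D^2\mathcal E_L\,L\ \ge\ \partial_\tau\mathcal E_L-|\mathbb D|^2-c_1/2 .$$

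*Proof.* By an affine change of variables we may evaluate at $x=0$ and $L=\mathrm{Id}$. Put $q=|z|^2/A$, $a=-\nabla\log G=z/(1+q)$ and $\beta=\nabla\ell$. A direct computation gives
$$\frac{\partial_\tau G_L+\Delta G}{G}=N-z\cdot a+|a|^2-\operatorname{div}a=\frac{q\,(N+2-(A-N)q)}{(1+q)^2}\le\epsilon_A,$$
where $\epsilon_A=(N+2)^2/(4(A-N))$. Hence $\partial_\tau\ell\le\epsilon_A-\Delta\ell-|\beta|^2$.

Since $\mathcal E_L(0)=\int G(z)\ell_L(Lz)\,dz$, integration by parts gives
$$\partial_\tau\mathcal E\le\epsilon_A-\int G\big((a+z)\cdot\beta+|\beta|^2\big),\qquad(\mathrm{Id}-\mathbb D):D^2\mathcal E=\int G\,\beta\cdot(a-\mathbb Da).$$
Completing the square in $\beta$,
$$-2(\mathrm{Id}-\mathbb D):D^2\mathcal E-\partial_\tau\mathcal E\ge-\epsilon_A-\int G\,\big|\mathbb Da+\tfrac12(z-a)\big|^2.$$
As $A\to\infty$, $G$ tends to the standard Gaussian and the right side tends to $-|\mathbb D|^2$, uniformly in $\mathbb D$. ∎

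Fix this $A$. It does not depend on $\delta$.

### 3.2. The feedback flow

Choose a smooth $f:\mathbb R\to\mathbb R$, affine near $\pm\infty$, with
$$f(0)=0,\quad f\le1,\quad f'>0\text{ on }(-\infty,1-\delta],\quad f\le-N-1\text{ off }[-\delta,1+\delta].$$
Choose a smooth $g>0$, constant near $\pm\infty$, with $g=f'$ on $(-\infty,1-\delta]$ and $-c_1/(3N)\le f'/g\le1$ everywhere. For a symmetric matrix $H$, set
$$L=R\,g(H)^{1/2},\qquad\mathbb D=(1-f'/g)(H),\qquad\chi=\chi_0\big(N-|\mathbb D|^2-s(\tau)\big).$$
Here $\chi_0$ is smooth with values in $[0,1]$, vanishes below $c_1$, and equals $1$ above $2c_1$.

If $n$ eigenvalues of $H$ are at most $1-\delta$, then $N-|\mathbb D|^2\ge n-c_1$. Therefore
$$\chi<1\ \Longrightarrow\ \text{at most }\lfloor s(\tau)\rfloor\text{ eigenvalues of }H\text{ are }\le1-\delta.\tag{3.1}$$

Let $T=4(N+1)/(c_1\delta)$. In the rest of §3, constants depend on $N,\sigma,\delta$ but not on the small parameter $p$. Define a slow clock by
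$$\theta=\frac{R^N\varrho_R}{\mathfrak m(R)},\qquad U=1+p\int_0^\tau\theta^p\,d\tau',\qquad\omega=-T\partial_\tau U^{-p}=Tp^2\theta^pU^{-1-p}.$$
Since $|\partial_\tau\log\theta|\le C$ and $\theta|_{\tau=0}\le C$, we have $\theta^p\le CU$. Together with Harnack this gives
$$\omega\le Cp^2,\quad\int\omega\,d\tau\le T,\quad|\partial_\tau\log\omega|\le Cp,\quad\frac{\omega(\tau,y)}{\omega(\tau,x)},\ \frac{U(\tau,y)}{U(\tau,x)}\le\Big(1+\frac{|x-y|}R\Big)^{Cp}.\tag{3.2}$$

For each $(t,x)$, solve the ordinary differential equation
$$\partial_\tau H=-\omega\chi R^2\,\operatorname{sym}\int_{|z|\le R/p}\nabla\ell_L(x-z)\otimes\nabla G_L(z)\,dz,\qquad H|_{\tau=0}=0.\tag{3.3}$$
Its right side equals $\omega\chi(-R^2D^2\mathcal E_L+O(p))$. It is bounded by $C\omega$ and is $C\omega$-Lipschitz in $H$. Since $\varrho_L\ge1$, (2.1) shows that the solution is smooth in $x$ and $C^1$ in $t$. Gronwall's inequality gives
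$$|\partial_\tau H|\le C\omega,\qquad R|\nabla H|\le Cp^2.\tag{3.4}$$

Put $\mathcal F=\mathcal E_L+\log(R^N/\mathfrak m(R))$, with $L$ evaluated along the flow. Then $|\mathcal F-\log\theta|\le C$. We have $L(\mathrm{Id}-\mathbb D)L=R^2f'(H)$, and the variation of $H$ contributes $O(\omega)$ to $d\mathcal F/d\tau$. So Lemma 6 and the definition of $\chi$ give
$$\partial_\tau\operatorname{tr}f(H)\ge\tfrac12\omega\chi\Big(\frac{d\mathcal F}{d\tau}+\frac{c_1}2\Big)-Cp\,\omega .$$

In $\tau$, the function $\chi$ has total variation at most $C$, including its single jump. The function $\omega\chi$ has total variation at most $Cp$. Integration by parts therefore yields
$$\int_0^\tau\omega\chi\frac d{d\tau}(\mathcal F-\log\theta)=O(p),\qquad\int_0^\tau\omega\chi\,\partial_\tau\log\theta\ge\frac1p\int_0^\tau\chi\,\partial_\tau\omega=O(p).$$
The inequality holds because $U$ is increasing. Consequently
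$$\operatorname{tr}f(H(\tau))\ge\frac{c_1}4\int_0^\tau\omega\chi\,d\tau'-Cp .$$
For small $p$, the choice of $f$ now implies
$$-\delta\le H\le1+\delta,\qquad\int\omega\chi\,d\tau\le\delta T.\tag{3.5}$$

### 3.3. The field and its derivative

Set
$$\bar H(\tau)=\int_0^\tau U^{-p}\partial_\tau H\,d\tau'=U^{-p}H+\frac1T\int_0^\tau\omega H\,d\tau'.$$
This is a convex combination of values of $H$. With $\bar\omega=U^{-p}\omega\chi$, and with $\bar\omega$ and $L$ evaluated at $(\tau,y)$, define
$$X_1(x)=-\iint R^2\bar\omega\,G_L(x-y)\,\nabla\ell_L(y)\,dy\,d\tau .$$
Then $|X_1|\le Cp^2$ and $|DX_1|\le C$.

In the formula for $DX_1(x)$, replace $\bar\omega$ and $L$ by their values at $x$. By (3.2) and (3.4), the integrand changes by at most $Cp\,\omega(\tau,x)(1+|x-y|/R)^2G_R(x-y)$. Thus
$$D^sX_1=\bar H(\tau_*)+O(p).\tag{3.6}$$
This proves part 1.

Suppose $x$ is dense at scale $r\ge r_*$, with $\Lambda$ large. Then $er\le1$, and $\theta\ge\Lambda/C$ for $r\le R\le er$. Hence $U^{-p}\le\delta$ at $R=r$. By (3.5), apart from total weight $2\delta$, the average $\bar H(\tau_*)$ is taken over scales with $R>r$ and $\chi<1$. At these scales, (3.1) gives $\operatorname{tr}H\ge N-\lfloor s\rfloor-N\delta$. This proves part 2.

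### 3.4. The time derivative

Put
$$e_R=(\langle z\rangle^2G)_R*|\nabla u|^2,\qquad v_R=\frac{G_R*(|u||\nabla u|)}{\varrho_R},$$
$$m(\tau,x)=\int_0^\tau e^{(\tau'-\tau)/2}\int_{|z|\le R'/p}G_{R'}(z)\,v_{R'}(x-z)\,dz\,d\tau' .$$
By Cauchy–Schwarz and (2.1),
$$\varrho_Rv_R^2\le e_R,\qquad|\nabla\ell_L|+R|\dot\ell_L|+R^2|\nabla\dot\ell_L|+R^2|\partial_L\dot\ell_L|\le Cv_R.$$
By Harnack, $v_{R'}(x)$ is at most a constant times the inner integral in $m$. Differentiate $U$, $\omega$ and (3.3) in $t$. Using (3.2) and Gronwall, we get
$$R|\dot U|\le Cp^2Um,\qquad R|\dot\omega|\le Cp\,\omega(v_R+m),\qquad R|\dot H|+R|\partial_t\bar H|\le C\omega m.\tag{3.7}$$

For $|z|\le R'/p$, (3.2) gives $\omega(\tau,x)\le Ce^{Cp(\tau-\tau')}\omega(\tau',x-z)$. Also $G_{R'}*\varrho_R\le C\varrho_{R'}$. Cauchy–Schwarz and Fubini now give
$$\iint\omega\varrho_Rm^2\le C\iint\omega\varrho_Rv_R^2\le C\iint\omega e_R\le CK.\tag{3.8}$$
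The last step uses $(\langle z\rangle^2G)_R*\omega\le C\omega$ and $\int\omega\,d\tau\le T$.

By (3.7) and (3.8), the terms in which $\partial_t$ falls on $\bar\omega$ or $L$ contribute $O(pK)$ to $\int\zeta\dot X_1\cdot j$. In the remaining term we integrate by parts in $y$. Derivatives falling on $\bar\omega$ or $L$ again contribute $O(pK)$. So
$$\int\zeta\dot X_1\cdot j=\iint R^2\bar\omega\,\dot\ell_L\,\operatorname{div}G_L*(\zeta j)+O(pK).$$
Finally,
$$\operatorname{div}G_L*(\zeta j)=-\tfrac12\zeta\varrho_L\dot\ell_L+O\big(p\,\varrho_R^{1/2}e_R^{1/2}\big).$$
The main term is therefore nonpositive, and $\int\zeta\dot X_1\cdot j\le CpK$.

### 3.5. The third-order term

One integration by parts shows that
$$\langle\nabla\Delta\rho,\zeta X_1\rangle-\langle\nabla\Delta(\zeta\rho),X_1\rangle=O\big(\|\nabla\zeta\|_{C^1}\|X_1\|_{C^1}\|\rho\|_{W^{1,1}}\big)=O(p(K+1)).$$
For $w\in H^1$, let
$$d_R[w](y)^2=R^{-2}\inf_{\mathfrak a\text{ affine}}\int G_R(y-x)|w-\mathfrak a|^2\,dx.$$
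We have the Dorronsoro-type bound $\iint d_R[w]^2\le C\|\nabla w\|_2^2$ (compare [7]). To see it, take $\mathfrak a(y+z)=w(y)+z\cdot\nabla w_{\le1/R}(y)$, with a sharp frequency cutoff. By Plancherel,
$$\int d_R[w]^2\,dy\le CR^{-2}\int\min(R^4|\xi|^4,1)|\hat w|^2\,d\xi,$$
and we integrate in $\tau$.

Let $\mathfrak a_1$ and $\mathfrak a_2$ be the minimizers for $\zeta u$ and $u$ at $y$. They are orthogonal projections in $L^2(G_R(y-\cdot))$. The kernel $D^3G_L$ annihilates the quadratic polynomial $\mathfrak a_1\bar{\mathfrak a}_2$. Hence
$$R^2|D^3G_L*(\zeta\rho)|\le C\varrho_R^{1/2}\big(d_R[\zeta u]+d_R[u]\big).$$
Using $|\nabla\ell_L|\le Cv_R$, $\omega\le Cp^2$ and (3.8), we obtain
$$|\langle\nabla\Delta(\zeta\rho),X_1\rangle|\le C\iint\omega e_R^{1/2}\big(d_R[\zeta u]+d_R[u]\big)\le Cp(K+1).$$
Taking $p$ small proves Lemma 5. ∎

## 4. Integer $\sigma$

### 4.1. A Lipschitz field that expands on the dense set

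**Lemma 7.** *Let $k\ge1$ and $0<r_*\le1$. To each $0\le\rho\in L^1(\mathbb R^k)$ of sufficiently small mass one can assign a smooth vector field $Y[\rho]$ with the following properties. The smallness condition and all constants depend only on $k$.*

1. *$|DY|\le C$, and $\|Y\|_\infty\to0$ as $\|\rho\|_1\to0$, uniformly in $r_*$.*
2. *$\operatorname{div}Y(x)\ge1$ if $\rho(B(x,r))\ge Cr^k$ for some $r\ge r_*$.*
3. *If $\dot\rho=\operatorname{div}j+j_0$ with $j,j_0\in C_tL^1$, then $Y\in C^1_tC_b^3$ and $\int\rho|\dot Y|^2\le C\int(|j|^2+j_0^2)/\rho$.*
4. *$\int\rho|D^2Y|^2\le C\int|\nabla\rho|^2/\rho$.*

*Proof.* Apart from $R$, $\tau$ and $\tau_*$, the notation in this proof is local.

**Construction.** Let $\gamma_R$ be the Gaussian of covariance $R^2\mathrm{Id}$, and put $\rho_R=\gamma_R*\rho$. With $d\pi=(k+8)\lambda^{-k-9}d\lambda$ on $[1,\infty)$, set
$$\Gamma=\int\gamma_\lambda\,d\pi,\qquad\tilde\Gamma=\int(1+\lambda^2)\gamma_\lambda\,d\pi.$$
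Then $\Gamma\sim\langle z\rangle^{-2k-8}$ and $|D^n\tilde\Gamma|\le C\langle z\rangle^{-2k-6-n}$. Define
$$h=1-e^{-\rho_R},\quad F=\Gamma_R*h,\quad\beta^2=R^2\,\Gamma_R*\big(e^{-\rho_R}|\nabla\rho_R|^2\big),\quad\xi=-R^2\nabla\tilde\Gamma_R*h .$$
The heat equation $\partial_\tau\gamma_R=-R^2\Delta\gamma_R$ and Cauchy–Schwarz give
$$\operatorname{div}\xi=\partial_\tau F+\beta^2,\qquad R^{n-1}|D^n\xi|\le C\min(1,\beta)\quad(0\le n\le3).\tag{4.1}$$
There is $c_2>0$ such that $F(\tau,x)\ge3c_2$ whenever $\rho(B(x,R))\ge R^k$. Take the mass at most $1$ and so small that $F_0:=F|_{\tau=0}\le c_2/8$.

Choose the following smooth functions.

* $\mathcal A$ is a compactly supported matrix function with $\mathcal A(S)=(\mathrm{Id}-2S)^{-\mathsf T}$ for $|S|\le\frac14$.
* $\psi_1$ takes values in $[0,1]$, vanishes below $c_2$ and equals $1$ above $2c_2$.
* $\psi_2$ is nonincreasing, with $\psi_2(0)=1$ and $\psi_2=0$ on $[1,\infty)$.

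For $T$ large and then $\epsilon$ small, solve at each point, from zero data,
$$\partial_\tau S=\mathcal A(\epsilon S)D\xi,\qquad\partial_\tau W=\psi_1(\operatorname{tr}S).$$
Put
$$w=\psi_2(W/T)^2,\qquad a=w\,\mathcal A(\epsilon S),\qquad Y=\int_0^{\tau_*}a\xi\,d\tau .$$
Call $(\tau,x)$ *active* if $W<T$. For each $x$, the active $\tau$ form an initial interval, and $a$ vanishes outside it.

**Parts 1 and 2.** Let $J=\int_0^\tau\beta^2\,d\tau'$. As long as $|\epsilon S|\le\frac14$, (4.1) gives
$$\operatorname{tr}S=\epsilon|S|^2+F-F_0+J.\tag{4.2}$$
We have $|\partial_\tau S|\le C$, and the active time spent in $\{\operatorname{tr}S\ge2c_2\}$ is at most $T$. So $\operatorname{tr}S\le CT$ on the active set. If $\epsilon T$ is small, a continuity argument shows that (4.2) holds on the whole active set, and that $\epsilon|S|^2+J\le CT$ there.

Suppose $\rho(B(x,r))\ge e^{kT}r^k$. Then $e^Tr\le1$, and $\operatorname{tr}S\ge2c_2$ at active scales $R\in[r,e^Tr]$. So $x$ is inactive at every scale $R\le r$. Equivalently,
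$$(\tau,x)\text{ active}\ \Longrightarrow\ \rho(B(x,r))<e^{kT}r^k\quad\text{for all }r\ge R.\tag{4.3}$$

Write $\phi^*=\int_0^\tau e^{(\tau'-\tau)/4}\phi\,d\tau'$. Gronwall gives $R|DS|+R|DW|\le C\min(1,\beta^*)$. Hence
$$R|Da|\le C(\sqrt w/T+\epsilon)\beta^*\mathbf 1_{\rm act},\qquad\int_{\rm act}(\beta^2+\beta^{*2})\,d\tau\le CT.\tag{4.4}$$
It follows that
$$\Big|DY-\int w\,\partial_\tau S\,d\tau\Big|\le\frac1{2k}\int w\beta^2\,d\tau+\frac CT+C\epsilon T.$$
The integral on the left is a convex combination of values of $S$ on the closure of the active interval. So $DY$ is bounded. Also $|\xi|\le CR\min(1,R^{-k}\|\rho\|_1)$, which completes part 1.

If $\rho(B(x,r))\ge e^{kT}r^k$ with $r\ge r_*$, then $-\partial_\tau w\,d\tau$ is a probability measure carried by $\{\operatorname{tr}S\ge c_2\}$. Let $\mathfrak t\ge c_2$ be the mean of $\operatorname{tr}S$ for this measure. Integrating by parts and using (4.2),
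$$\int w\,\partial_\tau\operatorname{tr}S\,d\tau=\mathfrak t,\qquad\int w\beta^2\,d\tau\le\mathfrak t+F_0.$$
So $\operatorname{div}Y\ge c_2/4$ for suitable $T$ and $\epsilon$, which we now fix. Multiplying $Y$ by $4/c_2$ gives part 2.

**A square function.** For $v\in L^2(\rho)$ and $q=\gamma_R*(\rho v)$, we claim
$$\int_{\mathbb R}\!\int R^2\,\frac{|\nabla q|^2+q^2|\nabla\rho_R|^2}{(2+\rho_R)^5}\,dx\,d\tau\le C\int\rho v^2.\tag{4.5}$$
Indeed, for $i=1,2$ we have $0\le\int q^2/(i+\rho_R)\le\int\rho v^2$ and
$$\partial_\tau\int\frac{q^2}{i+\rho_R}=2R^2\int\frac{|(i+\rho_R)\nabla q-q\nabla\rho_R|^2}{(i+\rho_R)^3}.$$
The two vectors in the numerators differ by $\nabla q$. This controls $\nabla q$, and then $q\nabla\rho_R$.

**Two operator bounds.** For a function $\phi(\tau,x)$, put $\Psi=\Theta_R*|\phi|$, where $\Theta=\langle z\rangle^{-k-1}$. We claim
$$\Big\|\int_{\rm act}(\beta\Psi^*+\beta^*\Psi)\,d\tau\Big\|_{L^2(\rho)}+\Big\|\int a\,R\nabla\tilde\Gamma_R*\phi\,d\tau\Big\|_{L^2(\rho)}\le C\|\phi\|_{L^2(dx\,d\tau)}.\tag{4.6}$$
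By (4.3), $\Theta_R*(\rho\mathbf 1_{\rm act})\le C$ everywhere, and $\Theta_R*\rho\le C$ at active points. The first bound in (4.6) follows from this, (4.4) and Cauchy–Schwarz.

By duality, the second bound amounts to estimating $R\nabla\tilde\Gamma_R*(a\rho v)(y)$ in $L^2(dy\,d\tau)$ by $C\|v\|_{L^2(\rho)}$, entry by entry. Write $a(x)=a(y)+(a(x)-a(y))$.

At active $y$ we have $\rho_{\lambda R}(y)\le C$ for all $\lambda\ge1$. So (4.5) and Minkowski's inequality in $\lambda$ bound the term containing $a(y)$.

In the other term, $x$ or $y$ is active. By Cauchy–Schwarz, its square is at most
$$C\int R^{-k}\langle z\rangle^{-3k-13}|a(x)-a(y)|^2\rho v^2\,dx,\qquad y=x+Rz.$$
It thus suffices to show
$$\int|a(\tau,x)-a(\tau,x+Rz)|^2\,d\tau\le C\langle z\rangle^{2k+10}.\tag{4.7}$$
The size of $\Gamma$ gives $\beta^2(\tau,x+Rz)\le C\langle z\rangle^{2k+8}\beta^2(\tau,x)$. Let $\tau_x$ be the first time at which $J(\cdot,x)$ reaches a large constant, or $\tau_*$ if it never does.

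* For $\tau\le\tau_x$, (4.4) bounds the difference in (4.7) by $C\langle z\rangle^{k+5}\beta^*(\tau,x)$.
* For $\tau>\tau_x+\log\langle z\rangle$, the values of $J(\tau_x,\cdot)$ at the two points are comparable, so both points are inactive.
* In between, $a$ is bounded.

This proves (4.7), and hence (4.6).

**Part 3.** Take $\phi=R\dot h$. Use (4.5) for $j$, and $e^{-2\rho_R}(\gamma_R*j_0)^2\le\gamma_R*(j_0^2/\rho)$ for $j_0$. This gives $\|\phi\|_2^2\le C\int(|j|^2+j_0^2)/\rho$. We have $\dot\xi=-R\nabla\tilde\Gamma_R*\phi$, and Gronwall gives $R|\dot a|\le C\Psi^*\mathbf 1_{\rm act}$. Apply (4.6) to $\dot Y=\int(a\dot\xi+\dot a\xi)\,d\tau$.

**Part 4.** Take $\phi=RD^2h$. By (4.5) with $\rho v=\partial_l\rho$, we have $\|\phi\|_2^2\le C\int|\nabla\rho|^2/\rho$. Moreover $D^2\xi=-R\nabla\tilde\Gamma_R*\phi$ and
$$R^{-1}|D\xi|+|D^2\xi|+R|D^2\xi|^2+R|D^3\xi|\le C\Psi .$$
Differentiating the equations for $S$ and $W$ once gives $R|DS|^2+R|DW|^2\le C\Psi^*$. Differentiating again gives $R|D^2S|+R|D^2W|\le C\Psi^*$. Hence
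$$|Da||D\xi|+|D^2a||\xi|\le C(\beta^*\Psi+\beta\Psi^*)\mathbf 1_{\rm act},$$
and (4.6) applies. ∎

### 4.2. Proof of Proposition 4 for $\sigma=k\in\{1,\dots,N-1\}$

We return to the notation of §3. Constants $c,C$ now depend only on $N$. We choose $\epsilon$, $\delta_1$, $\lambda^{-1}$, $\mu$, $\Lambda^{-1}$ small, in this order. Let $X_1$ be given by Lemma 5 with parameter $\delta_1\le\epsilon^2$. We take $p\le\epsilon^2$ so small that the errors in (3.4) and (3.6) are much smaller than $\delta_1$.

**Planes.** Identify a $k$-plane with its orthogonal projection $\Pi$. Let
$$\mathcal C=\{0\le H\le1,\ \operatorname{tr}H\le N-k+\tfrac12\}.$$
For $H\in\mathcal C$, the $k$ smallest eigenvalues are at most $1-\frac1{2N}$. So $\mathcal C$ is covered by the open sets
$$O_\Pi=\{H:\ \Pi<2N(\mathrm{Id}-H)+\epsilon^2\mathrm{Id},\ \ \operatorname{tr}H<N-\tfrac14\}.$$
Choose finitely many $0\le\kappa_\Pi\in C_c^\infty(O_\Pi)$ with $\sum\kappa_\Pi\le1$, and with equality near $\mathcal C$. This choice precedes that of $\delta_1$.

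**Windows.** Put $\rho_R=G_R*\rho$ and
$$\vartheta=\frac{R^N\rho_R}{\lambda\mathfrak m(R)},\qquad V=\int_0^\tau\vartheta^3\,d\tau',\qquad\omega_2=\vartheta^3\psi(V).$$
Here $\psi\in C_c^\infty((0,\infty);[0,1])$ equals $1$ on $[2^{-3A},2^{3A+1}]$. We also use $\vartheta$ for $R>1$, where we set $V=0$. Write $\omega^\sharp=\vartheta^3\mathbf 1_{V\le C}$, allowing $C$ to increase finitely many times.

Since $|\partial_\tau\log\vartheta|\le C$,
$$V(\tau,y)\le C\ \Longrightarrow\ \vartheta(\cdot,y)\le C\text{ at all scales }\ge R.\tag{4.8}$$
By Harnack, $\omega^\sharp$ at scale $R$ and point $x+Rz$ is at most $C\langle z\rangle^{3k}$ times $\omega^\sharp$ at scale $\langle z\rangle R$ and point $x$. Therefore
$$\int\omega^\sharp(\tau,x+Rz)\,d\tau\le C\langle z\rangle^{3k},\qquad\iint\omega^\sharp e_R\le CK.\tag{4.9}$$

We also have the Hardy-type bound
$$\iint\omega^\sharp R^{-2}\rho_R\le CK.\tag{4.10}$$
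To prove it, suppose $\omega^\sharp>0$ and $\vartheta\sim2^{-i}$, where $i\ge-C$. Since $k\le N-1$, (4.8) gives $\rho_{aR}\le C2^ia^{-1}\rho_R$ for $a\ge1$. Taking $a$ to be a large multiple of $2^i$, we get $G_R*|G_{aR}*u|^2\le\rho_R/4$. Hence $\rho_R\le4G_R*|u-G_{aR}*u|^2$. By Plancherel,
$$\int R^{-2}\|u-G_{aR}*u\|_2^2\,d\tau\le C4^iK.$$
Summing with the weights $8^{-i}$ gives (4.10).

On the support of $\omega_2$ we have $V\ge c$. Since $\theta\ge\lambda\vartheta$, (4.8) gives $U\ge cp\lambda^p$ there. For large $\lambda$, $U^{-p}$ is therefore as small as we wish, so $\bar H$ barely changes after time $\tau$. With (3.4) and (3.6), this yields
$$|D^sX_1(x)-\bar H(\tau,y)|\le\delta_1\quad\text{if }\omega_2(\tau,y)\ne0\text{ and }|x-y|\le R.\tag{4.11}$$

**The correction.** Fix $\varphi\in C_c^\infty(B(0,1))$ with $\int\varphi^2=1$, and write $z=(x-y)/R$. Let $\rho^\flat$ be the density on $\Pi$ obtained by pushing forward
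$$\frac{\mu}{\lambda\mathfrak m(R)}\,\varphi(z)^2\rho(x)\,dx$$
under $x\mapsto\Pi z$. On the support of $\omega_2$ its mass is at most $C\mu$. So Lemma 7 applies, with $\|Y\|_\infty\le\epsilon_\mu$, where $\epsilon_\mu\to0$ as $\mu\to0$. Define
$$\Xi=R\varphi(z)^2\,Y[\rho^\flat](\Pi z),\qquad X_2=\sum_\Pi\iint\omega_2\,\kappa_\Pi(\bar H)\,R^{-N}\Xi\,dy\,d\tau,\qquad X=X_1+\epsilon X_2 .$$
By (4.9), $|X_2|+|DX_2|\le C$. This gives part 1 of Proposition 4.

**Divergence.** If $x$ is dense at scale $r_1$, then by (4.11) all the relevant $\kappa_\Pi$ vanish. So $\operatorname{div}X=\operatorname{div}X_1\ge N-\delta_1$.

Now let $x$ be dense at a scale $r\in[r_*,1]$. We claim that $\operatorname{div}X(x)\ge N-k+c\epsilon$. We may assume $\operatorname{div}X_1(x)\le N-k+\frac14$. Then $\sum\kappa_\Pi=1$ for every window containing $x$.

For such a window, (4.8) forces $(r/R)^k\le C\lambda/\Lambda$. If $|\varphi(z)|\ge\epsilon$ and $\Lambda$ is large, then
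$$\rho^\flat\big(B(\Pi z,r/R)\big)\ge\frac{\mu\epsilon^2\Lambda}{4\lambda}(r/R)^k,$$
so $\operatorname{div}Y(\Pi z)\ge1$. Thus $\operatorname{div}\Xi\ge\varphi^2-C\epsilon$ in all cases.

Also $V(\tau_*,x)\ge2$. While $V(\tau,x)\in[1,2]$, Harnack gives $\omega_2(\tau,y)\ge c\,\partial_\tau V(\tau,x)$ for $|x-y|\le R$. Hence $\operatorname{div}X_2(x)\ge c-C\epsilon$, which proves the claim.

**The quadratic form.** Let $B=B(y,R)$ and $\mathcal K_B=\int_B(|\nabla u|^2+R^{-2}\rho)$. Put $n=\mu/(\lambda\mathfrak m(R))$. By (2.1), $\dot\rho^\flat=\operatorname{div}j^\flat+j_0^\flat$, where $j^\flat$ and $j_0^\flat$ are the push-forwards of $-2nR^{-1}\varphi^2\Pi j$ and $2nR^{-1}\nabla(\varphi^2)(z)\cdot j$. Cauchy–Schwarz on the fibres gives
$$R^2\int\frac{|j^\flat|^2+|j_0^\flat|^2}{\rho^\flat}+R^{-2}\int\frac{|\nabla\rho^\flat|^2}{\rho^\flat}\le Cn\mathcal K_B.$$
Lemma 7 then yields
$$\int\rho|\dot\Xi|^2+|D\Xi|^2|\nabla u|^2+\rho|\Delta\Xi|^2\le C\mathcal K_B.$$

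The field $\Xi$ takes values in $\Pi$, and $\langle\nabla\Delta\rho,\zeta\Xi\rangle=\int\Delta(\zeta\Xi)\cdot\nabla\rho$. So every term of $\mathcal Q_\zeta(\Xi)$ contains a tangential derivative of $u$:
$$|\mathcal Q_\zeta(\Xi)|\le C\mathcal K_B^{1/2}\Big(\int_B\zeta|\Pi\nabla u|^2\Big)^{1/2}+Cp\int_B|u||\nabla u| .$$
Let
$$\mathcal D=\int\zeta\big((1+\delta_1)\mathrm{Id}-D^sX_1\big)[\nabla u]\ge0.$$
By (4.9)–(4.11) and the definition of $O_\Pi$, the terms $\mathcal Q_\zeta(\Xi)$ contribute at most
$$CK^{1/2}(\mathcal D+\epsilon^2K)^{1/2}+Cp(K+1)$$
to $\mathcal Q_\zeta(X_2)$.

It remains to differentiate the weights $\omega_2\kappa_\Pi(\bar H)$ in $t$. With $C'$ independent of $\mu$, this contributes at most
$$C'\epsilon_\mu\iint\omega^\sharp\rho_R^{1/2}e_R^{1/2}\,R\big(|\dot\vartheta|/\vartheta+|\partial_t\bar H|+|\dot V|\big).$$
Each of the three terms is at most $C'\epsilon_\mu K$.

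* For the first, use $R|\dot\vartheta|/\vartheta\le C(e_R/\rho_R)^{1/2}$ and (4.9).
* For the second, use (3.7), (3.8) and (4.9).
* For the third, $R^2\dot V^2\le C\int_0^\tau e^{\tau'-\tau}\omega^\sharp e_{R'}/\rho_{R'}\,d\tau'$ where $V\le C$. By Harnack, $\omega^\sharp e_{R'}/\rho_{R'}$ is bounded by $C$ times its convolution with $G_{R'}$, after enlarging the cutoff in $\omega^\sharp$. Since $G_{R'}*\rho_R\le C\rho_{R'}$, (4.9) gives $\iint\omega^\sharp\rho_RR^2\dot V^2\le CK$.

Choose $\mu$ so that $C'\epsilon_\mu\le\epsilon$. By Young's inequality,
$$\epsilon\mathcal Q_\zeta(X_2)\le2\mathcal D+C\epsilon^2(K+1).$$
Adding part 3 of Lemma 5 gives
$$\mathcal Q_\zeta(X)\le2\int\zeta|\nabla u|^2+C\epsilon^2(K+1).$$
Taking $\delta=C\epsilon^2$ and $\delta'=p$ proves Proposition 4. This completes the proof of Theorem 1. ∎

## 5. The mass-critical case

Estimate (5.2) below is a special case of [22, Proposition 2.3].

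Let $q=2+4/N$. Choose a nondecreasing $h\in C^4$ with $h=0$ on $[0,1]$, $h(r)=(r-1)^5$ on $[1,\frac32]$, and $h=1$ on $[2,\infty)$. Let $X=(1-h(|x|))x=\nabla a$, with $a(0)=0$. Then $a\sim\min(|x|^2,1)$ and $|X|^2\le Ca$. Put
$$V=\int a\rho,\qquad D=\int h|\nabla u|^2,\qquad A_i=\{|x|>1+2^{-i}\},\qquad P_i=\int_0^t\!\!\int_{A_i}|u|^q .$$
By (2.1) and (2.2), with constants depending only on $N$ and $M$,
$$V'(t)\le V'(0)+(8E+C)t-4\int_0^tD+C\sum_{i\ge0}16^{-i}P_i.\tag{5.1}$$

Suppose $\|u\|_{L^2(|x|>1)}\le\eta^{q-1}$ on $[0,t]$, where $\eta=\eta(N)$ is small. Take cutoffs $\chi_i$ equal to $1$ on $A_i$ and vanishing off $A_{i+1}$, with $|D^n\chi_i|\le C2^{ni}$. Then
$$F_i:=\|[\Delta,\chi_i]u\|_2\le C2^{7i/2}(D^{1/2}+1).$$
Split $[0,t]$ into at most $1+\eta^{-q}P_{i+1}$ intervals $J$ with $\|u\|_{L^q(J\times A_{i+1})}\le\eta$. Strichartz's estimate for $\chi_iu$ gives
$$\|u\|_{L^q(J\times A_i)}\le C\Big(\eta^{q-1}+\int_JF_i\Big).$$
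If $\int_JF_i\le\eta^{q-1}$, then $J$ contributes at most $C\eta^{q(q-1)}$ to $P_i$. Otherwise it contributes at most $\eta^q\le\int_JF_i$. Since $q>2$, for small $\eta$ we get
$$P_i\le\tfrac1{32}(P_{i+1}+1)+\int_0^tF_i.$$
The $P_i$ are bounded in $i$, so we may sum and absorb:
$$\sum16^{-i}P_i\le C+C\int_0^t(D^{1/2}+1).\tag{5.2}$$
Together with (5.1), this gives $V'(t)\le V'(0)+C+(8E+C)t$, as long as $V$ stays below a fixed small constant.

Apply this to $\lambda^{N/2}u(\lambda^2t,\lambda x)$ and let $\lambda\to\infty$. The mass is unchanged and the energy is $\lambda^2E$. Moreover $V(0)=o(1)$ and $|V'(0)|\le C\lambda K[u_0]^{1/2}V(0)^{1/2}=o(\lambda)$. Hence
$$V(t)\le o(1)+o(\lambda)\,t-2|E|\lambda^2t^2 .$$
The supremum of the right side over $t\ge0$ is $o(1)$, so the smallness of $V$ persists for large $\lambda$. The right side eventually becomes negative, while $V\ge0$. The forward lifespan is therefore finite. Time reversal completes the proof of Theorem 3. ∎
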